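\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\title{Conditional Disclosure of Secrets:\\ The Cost of Security Is Subexponential\\ in the Communication Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In conditional disclosure of secrets (CDS), Alice and Bob each send one signal to Carol, who must learn a secret bit exactly when their inputs satisfy a predicate $f$. If Alice and Bob can evaluate $f$ by exchanging $D$ bits with no security constraint, then the classical construction gives a CDS scheme of cost $O(2^D)$, and linear schemes cannot avoid the exponential. We show that cost $2^{O(\sqrt{D}\log D)}$ suffices for every predicate, with statistical correctness and security. The bound holds for any number of rounds and any input length. If the exchange takes $h$ rounds, then cost $D^{O(h)}$ suffices, so a constant number of rounds can be removed at polynomial cost. Both results extend to randomized protocols, with an additive term logarithmic in the input length.
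\end{abstract}

\section{Introduction}
A basic task of information theoretic cryptography is to compare the communication needed to solve a problem securely with the communication needed to solve it at all. Conditional disclosure of secrets (CDS), introduced by Gertner, Ishai, Kushilevitz and Malkin \cite{GIKM}, is one of the smallest settings in which this comparison is poorly understood.

Alice has an input $x$ and Bob has an input $y$. They share a secret $S$ and a noise variable $Z$, and they cannot talk to each other. Each sends a signal to Carol, who knows $x$ and $y$ but not $Z$. Carol must be able to decode $S$ when $f(x,y)=1$, and must learn essentially nothing about $S$ when $f(x,y)=0$. The aim is to make the signals short.

\subsection{Motivation}
Most work on CDS bounds the cost of the hardest predicate of a given input length. Li and Sun \cite{LiSun} ask instead how the cost depends on the particular instance $f$, and they characterize the instances that attain the highest possible rate. They let the secret length tend to infinity. In that limit all instances are within a constant factor of each other, because Applebaum and Arkis \cite{AA} achieve constant rate for every predicate with doubly exponentially long secrets.

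For short secrets the instance matters far more. The natural benchmark for an instance is its communication complexity $D$, the number of bits that Alice and Bob must exchange to evaluate $f$. If they could talk privately, they would evaluate $f$ and then release or withhold $S$, using $D+1$ bits in all. We ask how much more they need when they cannot talk and Carol sees everything they send.

The standard answer is $O(2^D)$ \cite{GIKM,AV}. Each accepting transcript corresponds to a rectangle of inputs. For each such rectangle, Alice sends a fresh noise bit $z$ if $x$ is one of its rows, and Bob sends $S+z$ if $y$ is one of its columns. To our knowledge, no general bound of the form $2^{o(D)}$ was known.

\subsection{Comparison to Previous Approach}
The known bounds fall into two groups.
\begin{itemize}
\item {\em Bounds in terms of the input length.} For $N$-bit inputs, the cost was reduced from $O(2^{N/2})$ \cite{BIKK,GKW} to $2^{O(\sqrt{N\log N})}$ by Liu, Vaikuntanathan and Wee \cite{LVW}, and recently to $2^{O(\log^2N)}$ by Ball, Podolskii and Prior \cite{BPP}. These schemes are perfectly correct and secure. With quantum signals and small errors, polynomial cost is achievable \cite{May}. The results apply to one-way protocols, by treating the message as the input. An interactive protocol of $D$ bits, however, may involve inputs of $\Theta(2^D)$ bits, and then they do not improve on $2^D$.
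\item {\em Bounds in terms of a representation of $f$.} A formula or span program for $f$ gives a linear scheme of comparable size \cite{GIKM}. The rectangle scheme above is of this kind, and Applebaum and Vasudevan \cite{AV} give an exponential bound for randomized protocols when errors are allowed. Linear schemes cannot do much better: the index predicate on a table of $T$ bits has $D=\log T+O(1)$ and needs linear cost $\Omega(\sqrt T)$ \cite{GKW}.
\end{itemize}
Our bounds depend on the protocol for $f$ and allow arbitrary interaction. The schemes are classical and non-linear. Like the imperfect schemes of \cite{AARV,AV}, they have an arbitrarily small statistical error. We do not obtain the perfect security required in \cite{LiSun}.

\subsection{Main Contribution and Technique}
The main result is that every predicate with communication complexity $D$ has a CDS scheme of cost $2^{O(\sqrt D\log D)}$ (see Theorem \ref{thm:main}). The same method gives cost $D^{O(h)}$ for protocols with $h$ rounds (see Theorem \ref{thm:rounds}).

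We cut the protocol into blocks of $\ell$ bits. Suppose that secrets can be disclosed conditionally on the node $v$ reached at the start of a block. Any predicate of the node reached at the end of the block is an inner product $\ip{a(x,v)}{b(y,v)}$ of length $2^\ell$. Neither Alice nor Bob knows $v$, so neither can form the required vector. Our key step handles this inner product with an {\em additive} cost proportional to $2^\ell$, while the cost of the earlier blocks is multiplied only by $2^{O(\log^2D)}$. Balancing the two terms gives the square root.

The step has two parts. First, we write the inner product as the parity of $k=O(\log^2D)$ random shares. Carol can compute all the shares, and Alice and Bob can jointly sample any one of them without knowing $v$. Second, from one share at a hidden position they generate a random string. One particular string never occurs if the parity is odd, whereas every allowed string occurs with noticeable probability if the parity is even. A slight perturbation can then be detected only in the odd case, and this perturbation carries the secret.

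Several ideas come from earlier work. The shares form a private information retrieval (PIR) scheme, and the use of PIR for CDS goes back to \cite{BIKK,LVW}. We build the shares by the degree reduction with masked products of \cite{BPP}. Our version replaces their flat extension and correlation lemma by a binary code, and spends one new share per stage. The hidden position and the rare perturbation are modeled on the quantum signed-cycle protocol presented by May \cite{May}. Our classical replacement costs $2^{O(k)}$, which is why $k$ must be small. The balance between block length and recursion depth follows Williams's square-root space simulation \cite{Williams}, which rests on the tree evaluation algorithm of Cook and Mertz \cite{CM}. A link between tree evaluation and PIR appears in \cite{HPR}.

\section{Problem Statement}
Let $\mathcal X,\mathcal Y$ be finite sets, let $\mathcal I\subseteq\mathcal X\times\mathcal Y$, and let $f:\mathcal I\to\{0,1\}$ be known to everyone. Logarithms are to base $2$ unless stated otherwise, and bits are elements of $\F$.

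A CDS scheme for a secret $S\in\F$ consists of a noise variable $Z$ on a finite set $\mathcal Z$, independent of $S$, and signals $A_x=A_x(S,Z)$ and $B_y=B_y(S,Z)$, which are bit strings of fixed lengths. The scheme has {\em error} $\epsilon$ if the following hold for all $(x,y)\in\mathcal I$.
\begin{itemize}
\item (Correctness) If $f(x,y)=1$, then some decoder, which may depend on $(x,y)$, recovers either value of $S$ from $(A_x,B_y)$ with probability at least $1-\epsilon$.
\item (Security) If $f(x,y)=0$, then the distributions of $(A_x,B_y)$ for $S=0$ and for $S=1$ are within total variation distance $\epsilon$.
\end{itemize}
The {\em cost} of a scheme is the total length of the two signals plus $\lceil\log|\mathcal Z|\rceil$, so our upper bounds cover both communication and randomness. Computation is unrestricted. Let $c_\epsilon(f)$ be the least cost of a scheme with error $\epsilon$, and let $c(f)=c_{1/20}(f)$.

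\subsection{Protocol Representation of $f(x,y)$}
We use the standard notions of communication complexity \cite{KN}.

\begin{definition}[Protocol]
A {\em $D$-bit protocol} is a binary tree of depth at most $D$ whose leaves are labeled by bits. Every internal node belongs to Alice or to Bob, and its owner chooses a child as a function of the node and of the owner's input. The protocol {\em computes} $f$ if every $(x,y)\in\mathcal I$ leads to a leaf labeled $f(x,y)$. It has {\em $h$ rounds} if the owner changes at most $h-1$ times along any path from the root.
\end{definition}

\begin{definition}[Randomized Protocol]
A {\em randomized $D$-bit protocol} for $f$ is a distribution on $D$-bit protocols that outputs $f(x,y)$ with probability at least $2/3$ for every $(x,y)\in\mathcal I$. It has $h$ rounds if every protocol in its support does.
\end{definition}

We assume $D\ge2$, $h\ge 1$ and $0<\epsilon\le1/20$ throughout. All implied constants are absolute.

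\section{Results}
The first result applies to protocols with any number of rounds.

\begin{theorem}\label{thm:main}
If $f$ is computed by a $D$-bit protocol, then
\[
c_\epsilon(f)\le 2^{O(\sqrt D\log D)}\log^3(1/\epsilon).
\]
\end{theorem}

The proof is in Section \ref{sec:main}. We give two examples. The first shows what the theorem gains, and the second shows how a parity can hide a secret.

\begin{example}
Take a complete binary tree of even depth $D$. Alice's input selects a child at every internal node of even depth, and Bob's input does so at every node of odd depth. Let $f$ be the direction of the last step on the resulting path from the root. The inputs have $N=\Theta(2^D)$ bits, and the rectangle scheme costs $\Theta(N)$. The predicate contains the index predicate on $2^{D/2}$ entries, so linear schemes cost $\Omega(N^{1/4})$ by \cite{GKW}. Theorem \ref{thm:main} gives
\[
c(f)\le 2^{O(\sqrt{\log N}\log\log N)}=N^{o(1)}.
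\]
More generally, the cost is $N^{o(1)}$ for every predicate with $D=o\big((\log N/\log\log N)^2\big)$.
\end{example}

\begin{example}\label{ex:parity}
Suppose that Carol knows $s\in\F^3$, while the senders know only a uniform position $i$, hidden from Carol, and the bit $s_i$. They send a uniform string $t$ of odd weight subject to $t_i\ne s_i$. Carol sees the following distributions.
\[
\begin{array}{c|cccc}
 & t=100&t=010&t=001&t=111\\ \hline
s=100\ \text{(odd)}&0&1/3&1/3&1/3\\
s=000\ \text{(even)}&1/6&1/6&1/6&1/2
\end{array}
\]
When $S=1$, the senders replace $t$ by a uniform odd string with a small probability $\theta$. In the first row the event $t=s$ proves that $S=1$, and it occurs within about $1/\theta$ samples. In the second row Carol needs about $1/\theta^2$ samples to notice anything. A number of samples between these two discloses $S$ only when the parity is odd.
\end{example}

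The second result gives a much smaller cost when there are few rounds.

\begin{theorem}\label{thm:rounds}
If $f$ is computed by a $D$-bit protocol with $h$ rounds, then
\[
c_\epsilon(f)\le D^{O(h)}\log^3(1/\epsilon).
\]
\end{theorem}

Applied to the trivial two-round protocol, Theorem \ref{thm:rounds} gives cost $N^{O(1)}$ for any predicate on $N$-bit inputs. This is smaller than the cost in \cite{BPP}, although that scheme has no error. Both theorems carry over to randomized protocols.

\begin{corollary}\label{cor:rand}
If $f$ has $N$-bit inputs and a randomized $D$-bit protocol with $h$ rounds, then
\[
c(f)\le\min\big\{2^{O(\sqrt D\log D)},\,D^{O(h)}\big\}+O(\log N).
\]
\end{corollary}

Theorem \ref{thm:rounds} and Corollary \ref{cor:rand} are proved in Section \ref{sec:rounds}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
We first construct the shares and analyze the sampling procedure of Example \ref{ex:parity}. We then combine them into a composition lemma and apply it to the blocks of the protocol.

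\subsection{Splitting a function into few shares}
Every function on $\F^n$ with values in $\F$ is a unique multilinear polynomial, and its degree is the degree of that polynomial. Constants have degree $0$. We write $u^T=\prod_{i\in T}u_i$, and $|u|$ for the Hamming weight of $u$.

\begin{lemma}[Degree Reduction]\label{lem:degree}
For every $F:\F^n\to\F$ there is a function $P:\F^n\times\F^{n\times n}\to\F$ such that, for all $\alpha\in\F^n$ and $\beta\in\F^{n\times n}$, the function
\[
u\ \mapsto\ F(u+\alpha)+P(u,\ \beta+u\alpha^{\top})
\]
has degree at most $0.9\deg F$.
\end{lemma}

\begin{proof}
Let $r=\deg F$. If $r=0$, take $P=0$. Otherwise put $d=\lfloor r/10\rfloor$, so that $0\le r-d-1\le0.9r$. Expanding the monomials of $F$ writes $F(u+\alpha)$ as a sum of terms $u^T\alpha^V$ with $|T|+|V|\le r$. Terms with $|T|\le r-d-1$ already have small degree in $u$. For each remaining term we construct a function $P_{T,V}$ such that
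\begin{equation}\label{eq:goal}
P_{T,V}(u,\beta+u\alpha^\top)=u^T\alpha^V+(\text{terms of degree at most $r-d-1$ in $u$}).
\end{equation}
The sum of these functions is the required $P$.

Fix such a term. It has $|T|\ge r-d\ge9d$ and $|V|\le d$. There is a matrix $G\in\F^{T\times V}$ with $|G\xi|>2d$ for every nonzero $\xi\in\F^V$. This is vacuous if $V$ is empty. Otherwise a uniform matrix fails with probability at most
\[
2^{|V|}\,2^{(H_2(2/9)-1)|T|}\le 2^{(1/9+0.77-1)|T|}<1,
\]
where $H_2$ is the binary entropy function. Let $\psi:\F^T\to\F$ be the indicator of the Hamming ball of radius $d$ around $G\mathbf 1$, where $\mathbf 1$ is the all-one vector. Put $\gamma=G\alpha_V$, where $\alpha_V$ is the restriction of $\alpha$ to $V$. The distance property of $G$ gives
\begin{equation}\label{eq:flat}
\psi(\gamma+e)=\alpha^V\qquad\text{whenever }|e|\le d.
\end{equation}

Write $\psi(w)=\sum_{K\subseteq T}\psi_Kw^K$. For a matrix $W\in\F^{n\times n}$, define
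\[
P_{T,V}(u,W)=\sum_{K\subseteq T}\psi_K\,w^K\,u^{T\setminus K},
\qquad\text{where } w_i=\sum_{j\in V}G_{ij}W_{ij}\quad(i\in T).
\]
This function does not depend on $\alpha$ or $\beta$. For $W=\beta+u\alpha^\top$ we have $w_i=\eta_i+u_i\gamma_i$, where $\eta_i=\sum_{j\in V}G_{ij}\beta_{ij}$ does not depend on $u$. Expanding the products gives
\begin{equation}\label{eq:expand}
P_{T,V}(u,\beta+u\alpha^\top)=\sum_{E\subseteq T}\Delta_E\,\eta^E\,u^{T\setminus E},
\qquad \Delta_E=\sum_{E\subseteq K\subseteq T}\psi_K\,\gamma^{K\setminus E}.
\end{equation}
Here $\Delta_E$ is the coefficient of $e^E$ in the multilinear polynomial $e\mapsto\psi(\gamma+e)$. Over $\F$, this coefficient is the sum of $\psi(\gamma+e)$ over the $2^{|E|}$ vectors $e$ supported in $E$. By (\ref{eq:flat}), $\Delta_\emptyset=\alpha^V$, and $\Delta_E=0$ for $1\le|E|\le d$. Every other term of (\ref{eq:expand}) has degree at most $|T|-d-1\le r-d-1$ in $u$. This proves (\ref{eq:goal}).
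\end{proof}

Repeating the reduction splits $F(v)$ into logarithmically many shares. We will need the following structure of the points at which the shares are evaluated.

\begin{definition}[Frame]
A {\em $(k,q)$-frame} on $\F^n$ is a list of maps $\Phi_1,\dots,\Phi_k:\F^q\times\F^n\to\F^q$ such that $\Phi_i(z,v)$ is bijective in $z$ for each fixed $v$, and affine in $v$ for each fixed $z$. We write $z_i(\rho,v)$ for the unique $z$ with $\Phi_i(z,v)=\rho$.
\end{definition}

In PIR terms, $v$ is the index, $\rho$ is the randomness of the user, and $z_i(\rho,v)$ is the query to server $i$.

\begin{lemma}[Shares of a Function]\label{lem:shares}
Let $k=\lfloor7\log n\rfloor+2$ and $q=(k-1)(n+n^2)$. There is a $(k,q)$-frame on $\F^n$ with the following property. For every $M$ and every $F:\F^n\to\F^M$ there are functions $F_1,\dots,F_k:\F^q\to\F^M$ such that
\begin{equation}\label{eq:shares}
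F(v)=\sum_{i=1}^kF_i\big(z_i(\rho,v)\big)\qquad\text{for all }\rho\in\F^q,\ v\in\F^n.
\end{equation}
\end{lemma}

\begin{proof}
Write $\rho=(\rho_1,\dots,\rho_{k-1})$ with $\rho_i=(\alpha_i,\beta_i)\in\F^n\times\F^{n\times n}$. Put $v^{(0)}=v$ and, for $1\le i<k$,
\[
v^{(i)}=v^{(i-1)}+\alpha_i,\qquad W_i=\beta_i+v^{(i)}\alpha_i^\top.
\]
For $i<k$, let $z_i(\rho,v)$ be $\rho$ with its $i$th block replaced by $(v^{(i)},W_i)$. Let $z_k(\rho,v)=\rho$.

These maps can be inverted. For $i<k$, the map $\Phi_i(z,v)$ keeps all blocks of $z$ other than the $i$th, and replaces the $i$th block $(u,W)$ by
\[
(\alpha,\ W+u\alpha^\top),\qquad\text{where }\alpha=u+v+\alpha_1+\dots+\alpha_{i-1}.
\]
The vectors $\alpha_1,\dots,\alpha_{i-1}$ are read from $z$, so this is affine in $v$ for fixed $z$. Together with $\Phi_k(z,v)=z$, we have a frame.

The frame does not depend on $F$, so we may treat the coordinates of $F$ separately and assume $M=1$. Fix a choice of $P$ in Lemma \ref{lem:degree} for every function on $\F^n$. Let $R_0=F$. For $1\le i<k$, let $P_i$ be the choice for $R_{i-1}$, and define
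\[
R_i(u)=R_{i-1}(u+\alpha_i)+P_i(u,\ \beta_i+u\alpha_i^\top).
\]
The function $R_i$ is determined by $\rho_1,\dots,\rho_i$, and the function $P_i$ is determined by $\rho_1,\dots,\rho_{i-1}$. Since $\deg R_{k-1}\le0.9^{k-1}n<1$, the function $R_{k-1}$ is a constant determined by $\rho$.

Setting $u=v^{(i)}$ gives $R_{i-1}(v^{(i-1)})=R_i(v^{(i)})+P_i(v^{(i)},W_i)$. Summing over $i$, we obtain
\[
F(v)=\sum_{i=1}^{k-1}P_i(v^{(i)},W_i)+R_{k-1}.
\]
The $i$th term of the sum is a function of $z_i(\rho,v)$ alone, and the last term is a function of $z_k(\rho,v)=\rho$ alone. This is (\ref{eq:shares}).
\end{proof}

The parameters $k$ and $q$ do not depend on $M$. This is what keeps the length of the inner product out of the multiplicative cost.

\begin{lemma}[Shares of an Inner Product]\label{lem:product}
Let $n\ge2$, $a:\mathcal X\times\F^n\to\F^M$ and $b:\mathcal Y\times\F^n\to\F^M$. There is a $(k,q)$-frame with $2\le k=O(\log^2n)$ and $q=O(n^2\log n)$, and there are functions $a_i,b_i$ with values in $\F^M$, such that for all $x,y,v,\rho$,
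\begin{equation}\label{eq:product}
\ip{a(x,v)}{b(y,v)}=\sum_{i=1}^k\big\langle a_i(x,z_i(\rho,v)),\ b_i(y,z_i(\rho,v))\big\rangle.
\end{equation}
If $a$ or $b$ does not depend on $v$, then we may take $k=O(\log n)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:shares} to $a(x,\cdot)$ for each $x$, and to $b(y,\cdot)$ for each $y$. Call the resulting functions $a'_i(x,\cdot)$ and $b'_j(y,\cdot)$. By bilinearity, for all $\rho$ and $\rho'$,
\[
\ip{a(x,v)}{b(y,v)}=\sum_{i,j}\big\langle a'_i(x,z_i(\rho,v)),\ b'_j(y,z_j(\rho',v))\big\rangle.
\]
This is (\ref{eq:product}) for the frame $\Phi_{ij}((z,z'),v)=(\Phi_i(z,v),\Phi_j(z',v))$, indexed by pairs $(i,j)$. If one of the two vectors does not depend on $v$, we split only the other one and use the frame of Lemma \ref{lem:shares} itself.
\end{proof}

\subsection{Hiding the secret behind a parity}\label{sec:sample}
Fix a $(k,q)$-frame with $k\ge2$, a point $v\in\F^n$ and functions $w_1,\dots,w_k:\F^q\to\F$. Define $s(\rho)\in\F^k$ by $s_i(\rho)=w_i(z_i(\rho,v))$, and put
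\[
\theta=\frac1{10^4\,k\,2^k},\qquad m=4\cdot10^4\,k\,4^k.
\]
Call a string odd or even according to its weight. A {\em sample} for the secret $S$ is generated as follows.
\begin{enumerate}
\item Draw $i\in\{1,\dots,k\}$ and $z\in\F^q$ uniformly and independently.
\item For each $\sigma\in\F$, draw a uniform odd string $t^{(\sigma)}\in\F^k$ whose $i$th bit differs from $\sigma$.
\item Toss a coin with probability $\theta$ of heads, and draw a uniform odd string $t^*$. If $S=1$ and the coin shows heads, replace both $t^{(0)}$ and $t^{(1)}$ by $t^*$.
\item The sample is $(\rho,t)$, where $\rho=\Phi_i(z,v)$ and $t=t^{(w_i(z))}$.
\end{enumerate}
Steps 1--3 use neither $v$ nor the functions $w_i$.

\begin{lemma}[Parity Test]\label{lem:parity}
Consider $m$ independent samples for the same secret $S$.
\begin{enumerate}
\item[(a)] If $s(\rho)$ is odd for every $\rho$, then the decoder that outputs $1$ exactly when some sample has $t=s(\rho)$ errs with probability at most $e^{-8}$.
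\item[(b)] If $s(\rho)$ is even for every $\rho$, then the distributions of the samples for $S=0$ and $S=1$ are within total variation distance $1/100$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every value of $i$, the map $\Phi_i(\cdot,v)$ is a bijection. Hence $\rho$ is uniform and independent of $i$, for either secret. Also $w_i(z)=s_i(\rho)$.

Fix $\rho$ and write $s=s(\rho)$. There are $2^{k-2}$ odd strings with a prescribed $i$th bit. Averaging over $i$, the conditional law of $t$ for $S=0$ is
\[
\mu(t)=\frac{|t+s|}{k\,2^{k-2}}\qquad(t\text{ odd}).
\]
For $S=1$ it is $(1-\theta)\mu+\theta\pi$, where $\pi(t)=2^{1-k}$ is the uniform law on odd strings.

(a) If $s$ is odd, then $\mu(s)=0$, so the decoder never errs for $S=0$. For $S=1$, each sample has $t=s(\rho)$ with probability $\theta2^{1-k}$. The decoder therefore errs with probability at most $\exp(-m\theta2^{1-k})=e^{-8}$.

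(b) If $s$ is even, then $|t+s|\ge1$ for every odd $t$, so $\pi(t)/\mu(t)\le k/2$. Relative entropy in nats is at most the $\chi^2$ divergence, which gives
\[
\mathrm{KL}\big((1-\theta)\mu+\theta\pi\,\big\|\,\mu\big)
\le\theta^2\sum_t\frac{(\pi(t)-\mu(t))^2}{\mu(t)}
\le\theta^2\sum_t\frac{\pi(t)^2}{\mu(t)}\le\frac{\theta^2k}2.
\]
Average over $\rho$ and add over the $m$ samples. By Pinsker's inequality, the total variation distance is at most $\sqrt{m\theta^2k/4}=1/100$.
\end{proof}

\subsection{The composition step}
To deliver samples to Carol we need two standard tools, whose short proofs we include. The first is a private simultaneous messages protocol in the sense of \cite{FKN}. The second is a form of polarization \cite{SV}; see \cite{AARV} for a sharper version for CDS.

\begin{lemma}[Private Inner Product]\label{lem:ip}
Suppose Alice has $a\in\F^M$ and Bob has $b\in\F^M$. Using $2M+1$ fresh noise bits, they can send $2M+2$ bits that determine $\ip ab$ and whose distribution depends only on $\ip ab$.
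\end{lemma}

\begin{proof}
Let $\xi,\xi'\in\F^M$ and $\zeta\in\F$ be uniform. Alice sends $a+\xi$ and $\ip{a+\xi}{\xi'}+\zeta$. Bob sends $b+\xi'$ and $\ip\xi b+\zeta$. The inner product of the two vectors plus the two extra bits equals $\ip ab$. The first $2M+1$ bits sent are uniform, and this relation determines the last one.
\end{proof}

\begin{lemma}[Error Reduction]\label{lem:amp}
For every $f$, we have $c_\epsilon(f)\le6\,(c(f)+1)\log^3(1/\epsilon)$.
\end{lemma}

\begin{proof}
Start with a scheme of error $\delta$. Three independent runs with majority decoding have correctness error at most $3\delta^2$ and security error at most $3\delta$. Let $Q_0,Q_1$ be the distributions of their signals for the two secrets.

Now write $S=S_1+S_2$, where $S_1$ is a uniform noise bit, and disclose $S_1$ and $S_2$ independently in this way. The correctness error is at most $6\delta^2$. The difference of the two signal distributions is $\frac12(Q_0-Q_1)\otimes(Q_0-Q_1)$, so the security error is at most $9\delta^2$.

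One such step turns error $\delta$ into $9\delta^2$, and multiplies the quantity (cost $+\,1$) by at most $6$. Starting from $\delta=1/20$, the error after $j$ steps is at most $2^{-2^j}$. Take $j=\lceil\log\log(1/\epsilon)\rceil$.
\end{proof}

\begin{lemma}[Composition]\label{lem:comp}
Let $n\ge2$, $M\ge1$ and $g:\mathcal X\times\mathcal Y\to\F^n$. Suppose that each of the $2n$ predicates ``$g_j(x,y)=\sigma$'' has a scheme of error $1/20$ and cost at most $c_*$. Let
\[
f(x,y)=\big\langle a(x,g(x,y)),\ b(y,g(x,y))\big\rangle,
\]
where $a$ and $b$ are arbitrary functions with values in $\F^M$. Then
\[
c(f)\le2^{O(\log^2n)}(c_*+M).
\]
If $a$ or $b$ does not depend on its second argument, then $c(f)\le n^{O(1)}(c_*+M)$.
\end{lemma}

\begin{proof}
Take the frame and the functions $a_i,b_i$ from Lemma \ref{lem:product}. For inputs $(x,y)$, put
\[
v=g(x,y),\qquad w_i(z)=\ip{a_i(x,z)}{b_i(y,z)}.
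\]
By (\ref{eq:product}), the string $s(\rho)$ of Section \ref{sec:sample} has parity $f(x,y)$ for every $\rho$. Carol knows $x$ and $y$, so she can compute $v$ and the whole function $s(\cdot)$.

Let $\delta=1/(100nqm)$. By Lemma \ref{lem:amp}, each predicate ``$g_j=\sigma$'' has a scheme with error $\delta$ and cost at most $6(c_*+1)\log^3(1/\delta)$. We call these the inner schemes.

\medskip\noindent{\em The scheme.} Alice and Bob do the following $m$ times independently. Using $S$ and their noise, both carry out steps 1--3 of the sampling procedure, so both know $i$, $z$, $t^{(0)}$ and $t^{(1)}$. They deliver the two parts of the sample separately.
\begin{itemize}
\item {\em Delivering $\rho$.} Both know the coefficients $\lambda_0,\dots,\lambda_n\in\F^q$ of the affine map
\[
\Phi_i(z,u)=\lambda_0+\sum_{j=1}^nu_j\lambda_j.
\]
From their noise they draw $p_1,\dots,p_n\in\F^q$, uniform subject to $\sum_jp_j=\lambda_0$, and form the labels $K_{j,\sigma}=p_j+\sigma\lambda_j$. For every $j$ and $\sigma$, they use each of the $q$ bits of $K_{j,\sigma}$ as the secret in a run of the inner scheme for ``$g_j=\sigma$''. Every run has fresh noise.
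\item {\em Delivering $t$.} The $j$th bit of $t$ is
\[
t_j=t^{(0)}_j+\big(t^{(0)}_j+t^{(1)}_j\big)\ip{a_i(x,z)}{b_i(y,z)}.
\]
This is the inner product of a vector known to Alice and a vector known to Bob, both of length $M+1$. They send it by Lemma \ref{lem:ip}, with fresh noise for each $j$.
\end{itemize}

\noindent{\em Correctness.} Suppose $f(x,y)=1$. There are $nqm$ inner runs with $\sigma=v_j$. Except with probability $nqm\delta=1/100$, Carol decodes all of them. She then obtains $\rho=\sum_jK_{j,v_j}$ and $t$ for every sample. By Lemma \ref{lem:parity}(a), her total error is at most $1/100+e^{-8}<1/20$.

\medskip\noindent{\em Security.} Suppose $f(x,y)=0$. Consider the modified experiment in which all $nqm$ inner runs with $\sigma\ne v_j$ use the secret $0$. Conditioned on $S$ and on all noise outside the inner runs, the inner runs are independent and have fixed secrets. By their security, the modification changes the distribution of the signals by at most $nqm\delta=1/100$, for either value of $S$.

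In the modified experiment, condition on $S$ and on the outcomes of steps 1--3 for all samples. For each sample, the labels $(K_{1,v_1},\dots,K_{n,v_n})$ are uniform subject to having sum $\rho$. The inner runs depend only on these labels and on fresh noise. By Lemma \ref{lem:ip}, the remaining signals have a distribution that depends only on $t$, and they are independent of the inner runs.

The signals are therefore obtained from the $m$ samples through a channel that does not depend on $S$. By Lemma \ref{lem:parity}(b), their distributions for the two secrets are within distance $1/100$. In the real scheme the distance is at most $3/100<1/20$.

\medskip\noindent{\em Cost.} Outside the inner runs, one sample uses $O(nq+kM)$ bits of signals and noise. Since $m=2^{O(k)}$, the total cost is at most
\[
m\Big(12nq\,(c_*+1)\log^3(100nqm)+O(nq+kM)\Big)\le2^{O(k)}(nq)^2(c_*+M).
\]
The two claims follow from the bounds on $k$ and $q$ in Lemma \ref{lem:product}.
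\end{proof}

\subsection{Cutting the protocol into blocks}\label{sec:blocks}
Fix a $D$-bit protocol for $f$. It defines a path for every pair in $\mathcal X\times\mathcal Y$. Its tree has fewer than $2^{D+1}$ nodes, so we may name them by distinct strings in $\F^n$ with $n=D+1$.

Let $\ell\ge1$ be an integer. Let $g^{(j)}(x,y)\in\F^n$ be the node reached after $j\ell$ bits, or the final leaf if the protocol ends earlier. Define
\begin{equation}\label{eq:Cj}
C_j=\max_{\varphi:\F^n\to\F}c\big(\varphi\circ g^{(j)}\big).
\end{equation}
The map $g^{(0)}$ is constant, so $C_0\le1$.

Fix $j\ge1$ and $\varphi$. For each node $v$, list the nodes at which a block starting at $v$ can end. These are its descendants at distance $\ell$ and the leaves of its subtree at a smaller distance. There are at most $2^\ell$ of them. For the $\tau$th node $v_\tau$ in the list, let
\begin{itemize}
\item $a(x,v)_\tau=1$ exactly when $\varphi(v_\tau)=1$ and all moves of Alice on the path from $v$ to $v_\tau$ agree with $x$;
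\item $b(y,v)_\tau=1$ exactly when all moves of Bob on that path agree with $y$.
\end{itemize}
Pad both vectors with zeros to length $2^\ell$, and set them to zero if $v$ names no node. From a node $v$, exactly one listed path agrees with both inputs. Hence
\[
\varphi\big(g^{(j)}(x,y)\big)=\big\langle a(x,g^{(j-1)}(x,y)),\ b(y,g^{(j-1)}(x,y))\big\rangle.
\]

Apply Lemma \ref{lem:comp} with $g=g^{(j-1)}$, $c_*=C_{j-1}$ and $M=2^\ell$. It gives
\[
C_j\le\Gamma\,(C_{j-1}+2^\ell),\qquad\text{where }1\le\Gamma=2^{O(\log^2D)}.
\]
By induction, $C_j\le(2\Gamma)^j2^\ell$. On $\mathcal I$, the predicate $f$ is a function of the leaf $g^{(j)}$ for $j=\lceil D/\ell\rceil$. Therefore
\[
c(f)\le2^{\ell+O(\lceil D/\ell\rceil\log^2D)}.
\]
The choice $\ell=\lceil\sqrt D\log D\rceil$ gives $c(f)\le2^{O(\sqrt D\log D)}$. Lemma \ref{lem:amp} reduces the error to $\epsilon$ and completes the proof of Theorem \ref{thm:main}.\qed

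\begin{remark}
If the $1$-inputs of a total predicate can be partitioned into $\chi$ rectangles, then it has a protocol of $O(\log^2\chi)$ bits \cite{Yannakakis}. Lowering the exponent in Theorem \ref{thm:main} to $o(\sqrt D)$ would thus give cost $\chi^{o(1)}$ for all such predicates, including the clique versus independent set problem. We do not know whether this is possible.
\end{remark}

\section{Proof of Theorem \ref{thm:rounds} and Corollary \ref{cor:rand}}\label{sec:rounds}

\subsection{Protocols with few rounds}
Name the nodes as in Section \ref{sec:blocks}. Now let $g^{(j)}(x,y)$ be the node reached after $j$ rounds, or the final leaf if the protocol ends earlier, and define $C_j$ by (\ref{eq:Cj}).

The speakers alternate, starting with the owner of the root. If Alice speaks in round $j$, then $g^{(j)}$ is a function of $x$ and $g^{(j-1)}$. Every predicate $\varphi\circ g^{(j)}$ then has the form in Lemma \ref{lem:comp} with $M=1$ and $b\equiv1$. If Bob speaks, the same holds with $a\equiv1$. The second bound of that lemma gives
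\[
C_j\le D^{O(1)}(C_{j-1}+1).
\]
Since $C_0\le1$, we obtain $c(f)\le C_h\le D^{O(h)}$. Lemma \ref{lem:amp} completes the proof of Theorem \ref{thm:rounds}.\qed

\subsection{Randomized protocols}
Run a constant number of independent copies of the randomized protocol in parallel, and take the majority. This reduces its error to $1/200$, using $O(D)$ bits and at most $h+1$ rounds.

Following Newman \cite{Newman}, draw $O(N)$ protocols independently from the resulting distribution. By Hoeffding's inequality and a union bound over the at most $2^{2N}$ inputs, there is such a list in which, for every $(x,y)\in\mathcal I$, at most a fraction $1/100$ of the protocols err.

Each protocol in the list computes some predicate on $\mathcal X\times\mathcal Y$. Take a scheme of error $1/100$ for that predicate from Theorem \ref{thm:main} or Theorem \ref{thm:rounds}, and pad the signals to common lengths. Alice and Bob use their noise to select a uniform member of the list. Alice announces it with $O(\log N)$ bits, and they run its scheme.

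For every input in $\mathcal I$, the selected predicate agrees with $f$ except with probability $1/100$, and the selection is independent of $S$. Both the correctness error and the security error are therefore at most $2/100$. This proves Corollary \ref{cor:rand}.\qed

\section{Conclusion}
Every $D$-bit communication protocol can be replaced by a statistically secure CDS scheme of cost $2^{O(\sqrt D\log D)}$, and the cost is polynomial when the protocol has a constant number of rounds. The saving comes from a composition step in which a whole block of interaction is paid for additively.

Two questions remain open. The first is whether cost $D^{O(1)}$ is possible for every number of rounds. Our method loses a factor in every block, and we have no lower bound showing that this is necessary. The second is whether Theorem \ref{thm:main} holds with perfect correctness and security. The shares in Lemmas \ref{lem:shares} and \ref{lem:product} are exact, so all the error originates in the parity test of Lemma \ref{lem:parity}.

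\begin{thebibliography}{99}

\bibitem{GIKM}
Y.~Gertner, Y.~Ishai, E.~Kushilevitz, and T.~Malkin, ``Protecting data privacy in private information retrieval schemes,'' \emph{Journal of Computer and System Sciences}, vol.~60, no.~3, pp.~592--629, 2000.

\bibitem{LiSun}
Z.~Li and H.~Sun, ``Conditional disclosure of secrets: A noise and signal alignment approach,'' arXiv:2002.05691, 2020.

\bibitem{AA}
B.~Applebaum and B.~Arkis, ``On the power of amortization in secret sharing: $d$-uniform secret sharing and CDS with constant information rate,'' in \emph{TCC}, 2018.

\bibitem{AV}
B.~Applebaum and P.~N. Vasudevan, ``Placing conditional disclosure of secrets in the communication complexity universe,'' in \emph{ITCS}, 2019.

\bibitem{BIKK}
A.~Beimel, Y.~Ishai, R.~Kumaresan, and E.~Kushilevitz, ``On the cryptographic complexity of the worst functions,'' in \emph{TCC}, 2014.

\bibitem{GKW}
R.~Gay, I.~Kerenidis, and H.~Wee, ``Communication complexity of conditional disclosure of secrets and attribute-based encryption,'' in \emph{CRYPTO}, 2015.

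\bibitem{LVW}
T.~Liu, V.~Vaikuntanathan, and H.~Wee, ``Conditional disclosure of secrets via non-linear reconstruction,'' in \emph{CRYPTO}, 2017.

\bibitem{BPP}
M.~Ball, V.~Podolskii, and M.~Prior, ``Quasipolynomial-size private simultaneous messages, improved PIR and LDC,'' arXiv:2612.15483, 2026.

\bibitem{May}
A.~May, ``Conditional disclosure of secrets with polynomial randomness and quantum communication,'' arXiv:2612.12420, 2026. The protocol is attributed there to an AI system prompted by H.~Yuen.

\bibitem{AARV}
B.~Applebaum, B.~Arkis, P.~Raykov, and P.~N. Vasudevan, ``Conditional disclosure of secrets: Amplification, closure, amortization, lower-bounds, and separations,'' in \emph{CRYPTO}, 2017.

\bibitem{Williams}
R.~R. Williams, ``Simulating time with square-root space,'' in \emph{STOC}, 2025.

\bibitem{CM}
J.~Cook and I.~Mertz, ``Tree evaluation is in space $O(\log n\cdot\log\log n)$,'' in \emph{STOC}, 2024.

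\bibitem{HPR}
A.~Henzinger, E.~Pyne, and S.~Ragavan, ``Catalytic tree evaluation from matching vectors,'' preprint, 2026.

\bibitem{KN}
E.~Kushilevitz and N.~Nisan, \emph{Communication Complexity}. Cambridge University Press, 1997.

\bibitem{FKN}
U.~Feige, J.~Kilian, and M.~Naor, ``A minimal model for secure computation,'' in \emph{STOC}, 1994.

\bibitem{SV}
A.~Sahai and S.~Vadhan, ``A complete problem for statistical zero knowledge,'' \emph{Journal of the ACM}, vol.~50, no.~2, pp.~196--249, 2003.

\bibitem{Yannakakis}
M.~Yannakakis, ``Expressing combinatorial optimization problems by linear programs,'' \emph{Journal of Computer and System Sciences}, vol.~43, no.~3, pp.~441--466, 1991.

\bibitem{Newman}
I.~Newman, ``Private vs.\ common random bits in communication complexity,'' \emph{Information Processing Letters}, vol.~39, no.~2, pp.~67--71, 1991.

\end{thebibliography}
\end{document}
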